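\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{deff}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\begin{center}
{\Large Scattering on Graphs and the\\ Bohigas--Giannoni--Schmit Conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Introduction.}

Novikov \cite{N} showed that the Wronskian of two solutions of a real selfadjoint equation on a graph is a cycle. As a consequence, the solutions on a graph with $n$ tails define a Lagrangian plane, and the scattering matrix is a symmetric unitary matrix, that is, a point of $U(n)/O(n)$. This leaves open how the point is distributed as the energy varies, and how the eigenvalues are distributed when there are no tails. We answer both questions for almost all large regular metric graphs. The problems and the earlier results are as follows.

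1. Level statistics. Bohigas, Giannoni and Schmit \cite{BGS} conjectured that the levels of a chaotic system with time reversal symmetry have the local statistics of the Gaussian Orthogonal Ensemble (GOE). Kottos and Smilansky \cite{KS1} observed this for the Laplacian on well connected graphs with incommensurable edge lengths, which became a standard test of the conjecture. Star graphs are an exception \cite{BK}, and a general criterion was proposed in \cite{T}. The supersymmetric derivations \cite{GA,PW} rely on saddle point approximations that have not been justified.

2. Chaotic scattering. The scattering matrix is expected to follow the invariant measure on $U(n)/O(n)$, called the Circular Orthogonal Ensemble (COE), up to a linear-fractional map that accounts for direct reflection. See \cite{MPS,BlS,KS2,PW}.

3. Rigorous results for metric graphs. Energy averages are averages over a torus of phases \cite{BG}. Quantum ergodicity holds on expanding graphs under a delocalization hypothesis \cite{AISW}. For two ensembles of graphs the variance of mesoscopic linear statistics has the random matrix value \cite{MO}. See the survey \cite{BGn}. We know of no sequence of graphs with Kirchhoff conditions for which GOE statistics had been proved.

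4. Adjacency matrices of random regular graphs. Bulk universality was proved for growing degree in \cite{BHKY}, and edge universality for fixed degree in \cite{HMY}. Backhausz and Szegedy \cite{BS} proved that all almost eigenvectors are locally Gaussian. See also \cite{DM}.

{\bf We prove the predictions 1 and 2 for almost all regular graphs of any fixed degree $d\geq3$, for all rationally independent lengths in a fixed interval.} The graph and its lengths are held fixed, and the level statistics are obtained by averaging over the energy alone.

The proof combines two symmetries of the scattering matrix. Gaussian eigenfunctions make its law invariant under $O(n)$. Changing the phase of one edge gives a further symmetry, and together these generate $U(n)$. Section 2 uses the instability mechanism of \cite{AAT,AW} for localization on trees. Section 3 adapts the entropy and heat flow method of \cite{BS} to a random medium, using the neighbourhood types of \cite{BC} and a Fisher information inequality of the kind studied in \cite{CC}. The invariance obtained in Section 5 is known for random matrix models of scattering \cite{BFB}. Here we derive it for graphs and then deduce the level statistics from it.

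\section{Graphs with tails. The main theorems}

Fix $d\geq3$ and $\Lambda\geq1$. Let $G$ be a $d$-regular graph with $V$ vertices and $E=dV/2$ edges, of lengths $\ell_e\in[1,\Lambda]$. We consider the operator $-f''$ with the {\bf Kirchhoff conditions}: $f$ is continuous and its outgoing derivatives at every vertex sum to zero. Let $k_i^2$, $k_i\ge0$, be the eigenvalues. The mean spacing of the $k_i$ is $\Delta=\pi/\sum\ell_e$.

\begin{deff}
Let the lengths be rationally independent. The {\bf level process} $\Xi$ is the limit in law, as $K\to\infty$, of the configuration $\{(k_i-k)/\Delta\}$, where $k$ is uniform in $[0,K]$. The {\bf GOE process} is the limit as $n\to\infty$ of the eigenphases of an $n\times n$ COE matrix multiplied by $n/2\pi$.
\end{deff}

The GOE process is also the bulk limit of the Gaussian ensemble \cite{M}.

\begin{theorem}
There are sets $\mathcal G_V$ of simple $d$-regular graphs on $V$ labelled vertices, containing a fraction $1-o(1)$ of all such graphs, with the following property. For any sequence $G_V\in\mathcal G_V$ and any rationally independent lengths in $[1,\Lambda]$, the level processes converge in law to the GOE process. All correlation measures converge vaguely, and the nearest neighbour spacing distribution converges weakly, to those of the GOE.
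\end{theorem}

Given a set $A$ of $m$ edges, delete them and attach a half-line, or {\bf tail}, at each of the $2m$ freed places. Let $S_A$ be the scattering matrix of the resulting graph.

\begin{theorem}
The sets $\mathcal G_V$ can be chosen so that the following also holds. Let $A$ consist of $m\geq2$ uniformly chosen oriented edges, and let $k$ be uniform in $[0,K]$. As $K\to\infty$ and then $V\to\infty$, the matrix $S_A$ at the wave number $k$ converges in law to
\begin{equation}\label{poisson}
s+(1-|s|^2)^{1/2}\,S\,(1+\bar sS)^{-1}(1-|s|^2)^{1/2}.
\end{equation}
Here $S$ is a COE matrix. The diagonal matrix $s$ is independent of $S$, and its entries are independent copies of the reflection coefficient of the infinite tree, defined in Section 2.
\end{theorem}

A {\bf half-edge} $h$ is an edge $e$ together with one of its ends $v$. We write $h\in v$ and denote the other half of $e$ by $h'$. For a real solution of $-f''=k^2f$ put $a_h=f(v)+ik^{-1}f'_h(v)$, using the outgoing derivative. The Kirchhoff conditions say that $a_v=(a_h)_{h\in v}$ lies in the Lagrangian plane
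$$\cL=\{a\in\C^d:\sigma a=\bar a\},\qquad \sigma_{gh}=2/d-\delta_{gh}.$$
So the eigenfunctions are the solutions of
\begin{equation}\label{eq}
a_v\in\cL,\qquad a_{h'}=e^{i\theta_e}\bar a_h,
\end{equation}
with $\theta_e=k\ell_e$. Let $J$ exchange $h$ and $h'$, and put $D=\diag(e^{i\theta_e})$, $U=DJ\sigma$. The conjugation $a\mapsto\sigma\bar a$ has the fixed space $\cX=\bigoplus_v\cL$ and turns $U$ into $U^{-1}$. Hence $k>0$ has multiplicity $\dim\ker(1-U)$. By the Kronecker--Weyl theorem, energy averages become averages over {\bf independent uniform phases} $\theta_e$, and
$$\Xi=\{x\in\R:\ \det(1-U(\theta+x\Delta\ell))=0\},$$
counted with multiplicity. This process is stationary.

We also need symmetric matrices. Put $j=(e^{i\pi/4}+e^{-i\pi/4}J)/\sqrt2$, so that $j^2=J$, and write $a=D^{1/2}ju$. The edge equations in (\ref{eq}) say that $u$ is real. Its two components on $e$ form a vector $u(e)\in\R^2$. Introduce a damping by $z_e=e^{i\theta_e-\eta_e}$, $\eta_e>0$, and put
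$$Z=\diag(z_e),\quad \tilde U=Z^{1/2}j\sigma jZ^{1/2},\quad c(S)=(1+S)(1-S)^{-1},\quad F=c(\tilde U).$$
The matrix $F$ is symmetric, and its Hermitian part is
\begin{equation}\label{ward}
\Re F=(1-\tilde U)^{-1}(1-\tilde U\tilde U^*)(1-\tilde U^*)^{-1}>0.
\end{equation}
Eliminating the amplitudes outside $A$, we find that the block of $F$ on $A$ is
\begin{equation}\label{block}
F_A=c\,(Z^{1/2}jS_AjZ^{1/2}).
\end{equation}
Here $S_A$ is the scattering matrix continued to $|z_e|<1$. It is a symmetric contraction, holomorphic in the $z_e$, and {\bf it does not depend on $z_e$ for $e\in A$}. We write $F_e,S_e$ when $A=\{e\}$.

\begin{lemma}\label{elem}
Let $\eta\le1$ and $\eta\leq\eta_e\leq\Lambda\eta$ for all $e$.

(a) The mean of $F_e$ over $\theta_e$ is the identity matrix.

(b) $\sum_{e'\neq e}\|F_{ee'}\|^2\leq C\eta^{-1}\Tr\Re F_e$.

(c) If $F'$ is obtained by changing one phase, then $\sum_e\|F_e-F'_e\|\leq C/\eta$.

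(d) If every $\eta_e$ changes by a bounded factor, then so does $\Tr\Re F_e$.
\end{lemma}

Proof. For (a), expand (\ref{block}) in powers of $z_e$. Part (b) follows from (\ref{ward}) and $1-\tilde U\tilde U^*\geq\eta/C$. The $F_e$ are also the diagonal blocks of $c(Zj\sigma j)$. Changing one phase changes this matrix by a matrix of rank at most 2 and norm at most $C/\eta$, which gives (c). Part (d) is Harnack's inequality for a positive pluriharmonic function on the polydisc. $\square$

\medskip
For $\Im x>0$ let $F(x)$ and $S_A(x)$ correspond to $z_e=e^{i(\theta_e+x\Delta\ell_e)}$. The function $F(x)$ is meromorphic and is bounded at $i\infty$. Its real part vanishes on $\R\setminus\Xi$. At a point of $\Xi$ its residue is $(2i/\Delta)(\Pi\ell\Pi)^{-1}$, where $\Pi$ projects onto $\ker(1-\tilde U)$. The Herglotz representation is therefore
\begin{equation}\label{herglotz}
\Re F(x)=\frac1\pi\sum_\alpha\frac{\Im x}{|x-x_\alpha|^2}\,u_\alpha u_\alpha^t,\qquad
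\sum_e\ell_e|u_\alpha(e)|^2=2\sum_e\ell_e .
\end{equation}
Here the $x_\alpha$ are the points of $\Xi$, listed by increasing absolute value. The $u_\alpha$ are real eigenvectors, chosen $\ell$-orthogonal at multiple points.

\begin{lemma}\label{moments}
The number $N$ of points of $\Xi$ in an interval $I$ satisfies $\E N=|I|$ and $\E N^{p+1}\leq|I|\,\E(N+2)^p$. So its moments are bounded uniformly in the graph, and its variance is at most $2|I|$.
\end{lemma}

Proof. We use the argument of \cite{CGK}. Write $N=\sum_eN_e$, where
$$N_e=\frac{\ell_e}{2\sum\ell}\sum_{x_\alpha\in I}|u_\alpha(e)|^2 .$$
By (\ref{herglotz}) and Lemma \ref{elem}(a), the mean of $N_e$ over $\theta_e$ is $|I|\ell_e/\sum\ell$. As $\theta_e$ makes a full turn, the eigenphases of $U$ move monotonically and cross zero twice in total. So replacing $\theta_e$ by an independent copy gives a count $N'$ with $|N-N'|\leq2$. Now sum the inequalities $\E N_eN^p\leq\E N_e(N'+2)^p$. $\square$

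\medskip
{\bf Reduction to a random graph.} The configuration model is the uniform pairing of the $dV$ half-edges. From now on $G$ is random, and its law has a bounded density with respect to this model. The lengths are arbitrary functions of $G$, and the phases are independent and uniform given $G$. We shall prove the convergence in law of $\Xi$ and $S_A$ in this setting.

This is enough. Suppose that for infinitely many $V$ a fraction $\varepsilon$ of the simple graphs admit lengths for which the mean of some bounded continuous test function exceeds its predicted value by $\varepsilon$. The uniform law on these graphs has bounded density, because a pairing is simple with probability bounded below \cite{Bo}. This gives a contradiction. A diagonal argument over countably many test functions produces the sets $\mathcal G_V$.

We shall use freely that, with probability tending to one, all but $o(V)$ balls of any fixed radius in $G$ are trees.

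\section{Reflection on the infinite tree}

Let $\T$ be the $d$-regular tree with independent uniform phases, and let $z_e=\rho e^{i\theta_e}$ with $\rho<1$. For $h\in v$, cut the edge of $h$ and replace it by a tail at $v$. Let $s_h$ be the {\bf reflection coefficient} in this tail. The branch leaving $v$ through $h$ has the reflection coefficient $r_h=z_e^2s_{h'}$. With $M(r)=(1-r)/(1+r)$, the Kirchhoff conditions give
\begin{equation}\label{rec}
M(s_h)=\sum_{g\in v,\ g\neq h}M(r_g).
\end{equation}
The real part of this relation expresses the conservation of the Wronskian current of \cite{N}:
\begin{equation}\label{flux}
1-|s_h|^2=\sum_{g\neq h}|t_g|^2(1-|r_g|^2),\qquad t_g=\frac{1+s_h}{1+r_g}.
\end{equation}

The coefficient $s_h$ is a bounded holomorphic function of complex $\rho$, and the law of the phases is invariant under a common rotation. By Fatou's theorem, $s_h$ has a limit almost surely as $\rho\to1$. This limit is the coefficient in Theorem 2. From now on $r,s$ denote the limits, and $r^\rho,s^\rho$ the damped values. The $r_g$, $g\in v$, are independent and have rotation invariant laws. In particular $r_g\neq-1$ almost surely, and (\ref{rec}), (\ref{flux}) remain true in the limit.

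\begin{prop}\label{tree}
Almost surely $|s_h|<1$, and $\log(1-|s_h|^2)$ is integrable.
\end{prop}

Proof. By (\ref{flux}), the probability that $|s_h|=1$ equals its own $(d-1)$-st power. Suppose that it is 1. Direct a branch away from its root. All the forward coefficients $r_g$ are then independent and uniform on the circle, since each contains a fresh phase. The products $T_x$ of the factors $t_g$ along the paths from the root form a branching random walk. Its steps have the law
$$|t|^2=\frac{1+c_1^2}{1+(c_1+\dots+c_{d-1})^2},$$
with independent standard Cauchy variables $c_i$. If $w$ is the even density of $c_2+\dots+c_{d-1}$, then
$$\E|t|^\beta=\frac1\pi\iint(1+a^2)^{\beta/2-1}(1+b^2)^{-\beta/2}w(b-a)\,da\,db .$$
This function of $\beta$ is convex and invariant under $\beta\mapsto2-\beta$, so it is smallest at $\beta=1$. Also $\E\log|t|=\log(2/d)$. Hence, for every $\beta$,
$$(d-1)\E|t|^\beta\geq2(d-1)/d>1 .$$
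The Hammersley--Kingman--Biggins theorem \cite{Bi} applies when some positive moment of $|t|$ is finite. It states that almost surely
$$n^{-1}\max_{|x|=n}\log|T_x|\longrightarrow\inf_{\beta>0}\beta^{-1}\log\big((d-1)\E|t|^\beta\big).$$
The right side is positive, by the preceding bound and because $|t|$ is unbounded. Applying the theorem to each member of a fixed generation, we see that the number of $x$ in generation $n$ with $|T_x|>2$ tends to infinity. Fix $n$ so that this number is at least 3 with probability greater than $0.9$.

For $\rho<1$ put $\gamma^\rho=1-|r^\rho|^2>0$, and let $\gamma_*>0$ be a median of this variable. Iteration of (\ref{flux}) gives
$$\gamma^\rho_{\rm root}\geq\sum_{|x|=n}|T^\rho_x|^2\gamma^\rho_x .$$
The $r_x^\rho$ in generation $n$ are independent. Their arguments are uniform and independent of their moduli, and the moduli tend to 1. So as $\rho\to1$, the family $(T_x^\rho)$ differs by $o(1)$ in probability from a copy of $(T_x)$ independent of $(\gamma_x^\rho)$. For $\rho$ near 1 it follows that $\gamma^\rho_{\rm root}>\gamma_*$ with probability greater than $3/4$. This contradicts the definition of the median. Thus $|s_h|<1$.

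Now let $P(\varepsilon)=\Pb(1-|s_h|^2<\varepsilon)$. We have $|t_g|\geq|1+M(s_h)|^{-1}$ and $\Pb(|1+r_g|<\delta)\leq C\delta$. So all the $|t_g|$ are at least $\delta$ outside an event of probability $C\delta$. Taking $\delta=\varepsilon^{1/8}$ in (\ref{flux}), we get
$$P(\varepsilon)\leq P(\varepsilon^{3/4})^2+C\varepsilon^{1/8}.$$
Since $P(\varepsilon)\to0$, this gives $P(\exp(-(4/3)^i))=O(2^{-i})$. Integrability follows. $\square$

\medskip
We next construct a {\bf Gaussian solution} on the tree. Given $\theta$, let $Y^\rho$ be the centred Gaussian field with $Y_v^\rho\in\cL$ and covariance
$$\Re c(\rho U)=(1-\rho^2)|1-\rho U|^{-2}.$$
The same definition makes sense on a finite graph. We have $\E|Y^\rho_h|^2=1$. Since $|1-\rho U|^2\geq\rho|1-U|^2$,
\begin{equation}\label{res}
\E\big(|Y^\rho_h-e^{i\theta_e}\bar Y^\rho_{h'}|^2\,\big|\,\theta\big)\leq(1-\rho^2)/\rho .
\end{equation}
So any limit in law $(\theta,Y)$ as $\rho\to1$ solves (\ref{eq}).

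The block of the covariance at $v$ is $\Re c(r^\rho\sigma)$, where $r^\rho=\diag(r^\rho_h)_{h\in v}$. Hence, given $\theta$, the vector $Y_v$ has density proportional to $e^{-Q_v/2}$ on $\cL$, where
\begin{equation}\label{Qv}
Q_v(a)=\sum_{h\in v}q_{r_h}(a_h),\qquad q_r(a)=\frac{|a-r\bar a|^2}{1-|r|^2}.
\end{equation}
On $\cL$ we have $a_h=f+ib_h$ with $\sum b_h=0$, and
\begin{equation}\label{q}
q_r(f+ib)=f^2\Re M(r)+\frac{(f\Im M(r)+b)^2}{\Re M(r)} .
\end{equation}
Minimize (\ref{Qv}) with $a_h$ fixed and use (\ref{rec}). This shows that $Y_h\in\C$ has density proportional to $e^{-Q_e/2}$, where
\begin{equation}\label{Qe}
Q_e=q_{r_h}(a_h)+q_{s_h}(\bar a_h)=q_{r_h}(a_h)+q_{r_{h'}}(a_{h'}).
\end{equation}
By (\ref{block}), the covariance of the corresponding vector $u(e)$ is
$$C_e=\Re F_e^\infty>0,\qquad F_e^\infty=c\big(e^{i\theta_e}j\diag(s_h,s_{h'})j\big),\qquad\E\Tr C_e=2 .$$

The determinants of the two forms are
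$$\det Q_v=\frac{|\det(1-r\sigma)|^2}{\prod_h(1-|r_h|^2)},\qquad
\det Q_e=\frac{4|1-r_hs_h|^2}{(1-|r_h|^2)(1-|s_h|^2)} .$$
By rotation invariance, $\log|\det(1-r\sigma)|$ and $\log|1-r_hs_h|$ have mean zero. Let $\cH(\cdot|\theta)$ denote differential entropy conditioned on the phases and averaged over them. Using Proposition \ref{tree}, we obtain
\begin{equation}\label{bethe}
\cH(Y_v|\theta)-\frac d2\cH(Y_h|\theta)=\frac d2\log2 .
\end{equation}

\section{Entropy and Gaussian solutions}

Let $x$ assign a vector in $\C^p$ to every half-edge of $G$. The {\bf local distribution} of $x$ is the law of the lift of $(\theta,x)$ under a uniformly random covering $\T\to G$, with $G,\theta,x$ held fixed. It is invariant under all automorphisms of $\T$.

\begin{deff}
A law of a pair $(\theta,W)$ on $\T$ is {\bf realizable} if the following holds for each of its weak neighbourhoods: in the configuration model with uniform phases, the probability that some $x$ has its local distribution in that neighbourhood does not tend to zero. It is a {\bf random solution} if $\E|W_h|^2<\infty$ and all $p$ components of $W$ satisfy (\ref{eq}).
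\end{deff}

Realizable laws form a closed set, and their phases are independent and uniform. We need two more properties.

First, suppose that the local distributions of some random fields $x$ on our graphs converge in law to a random measure. {\bf This measure is almost surely realizable.} Indeed, the complement of the realizable set is covered by countably many open sets, each of which is reached with probability tending to zero.

Second, let $Y^\rho$ and $Y$ now have $p$ independent components, independent of $W$ given $\theta$. If $W$ is realizable, then so is $W+\sqrt t\,Y^\rho$. To see this, add the field $\sqrt t\,Y^\rho$ on the finite graph. The square root of its covariance is a norm limit of Laurent polynomials in $U$, so the law of large numbers for finitely dependent variables applies. Passing to a joint limit of $(\theta,W,Y^\rho)$, we find that $W+\sqrt t\,Y$ is realizable too.

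\begin{lemma}\label{entropy}
Every realizable random solution satisfies
$$\cH(W_v|\theta)\geq\frac d2\cH(W_h|\theta)+\frac{pd}2\log2 .$$
\end{lemma}

Proof. Put $X=W+\sqrt\delta\,Y^\rho$. We estimate in two ways the volume of the set of fields on $G$ that resemble $X$.

Fix $R$ and round the phases down to multiples $\hat\theta_e$ of $2\pi/2^R$. Let $T_0(h)$ be trivial. Let $T_{i+1}(h)$ consist of $\hat\theta_e$ and the multiset of the $T_i(g)$, where $g\neq h'$ runs over the half-edges at the vertex of $h'$. The {\bf type} of $h$ is $\tau_h=(T_R(h),T_R(h'))$, and we put $\tau_v=(\tau_h)_{h\in v}$. By induction on $i$, any new pairing that joins half-edges of mutually reversed types reproduces all the $T_i$ with $i\le R$. So in the configuration model, given all the types, the pairing is uniform among such pairings.

Choose a function $\psi(\tau_v,x_v)$ such that $\psi-|x_v|^2$ is bounded and continuous, $\psi$ is invariant under permutations of the half-edges at $v$, and $\int_{\cL^p}e^{-\psi}dx_v=1$ for every $\tau_v$. Choose also a finite partition $[\,\cdot\,]$ of $\C^p$ whose cells have null boundaries. Let $\mathcal A\subset\cX^p$ be defined by two conditions:

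(i) the average of $\psi(\tau_v,x_v)$ is at most $\E\psi(\tau_v,X_v)+\varepsilon$;

(ii) the frequencies of $(\tau_h,[x_h],[x_{h'}])$ are within $\varepsilon$ of the corresponding probabilities for $X$.

\noindent Below, $o(1)$ tends to zero as $V\to\infty$ and then $\varepsilon\to0$.

Given the types, (i) defines a set of volume at most $e^{V(\E\psi+\varepsilon)}$. For a fixed $x$, condition (ii) has conditional probability at most $e^{-(dV/2)(\mathcal I-o(1))}$, where $\mathcal I$ is the mutual information of $[X_h]$ and $[X_{h'}]$ given $\tau_h$. Indeed, a uniform matching of two classes of size $n$, with colour counts $n_a$ and $n'_b$, has pair counts $n_{ab}$ with probability
$$\frac{\prod n_a!\prod n'_b!}{n!\prod n_{ab}!}.$$
For a class matched with itself, counting ordered pairs, the probability is $\prod n_a!\big/\big((n-1)!!\prod_{a<b}n_{ab}!\prod_a n_{aa}!!\big)$. By Stirling's formula, the logarithm in both cases is minus the number of edges times the empirical mutual information, up to $O(\log V)$. There are only polynomially many tables of counts. Markov's inequality now shows that, with probability tending to one,
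\begin{equation}\label{upper}
V^{-1}\log\operatorname{vol}\mathcal A\leq\E\psi-\tfrac d2\,\mathcal I+o(1).
\end{equation}

For the lower bound, take a field $w$ whose local distribution is close to that of $W$. Along a subsequence it exists with probability bounded below. Project its vertex values onto $\cL^p$ and truncate them at a large fixed level. Then $w+\sqrt\delta\,Y^\rho$ belongs to $\mathcal A$ with conditional probability tending to one. The entropy of this Gaussian vector is
$$\tfrac12pdV\log\big(2\pi e\,\delta(1-\rho^2)\big)-p\log|\det(1-\rho U)|,$$
and minus the logarithm of its density is concentrated within $O(\sqrt V)$ of the entropy. The determinant term is $o(V)$ in probability, because every $\Tr U^i$, $i\geq1$, is a sum of local functions of the phases with mean zero. Hence
\begin{equation}\label{lower}
V^{-1}\log\operatorname{vol}\mathcal A\geq\tfrac{pd}2\log\big(2\pi e\,\delta(1-\rho^2)\big)-o(1).
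\end{equation}

Compare (\ref{upper}) with (\ref{lower}). By the variational formula for entropy, the infimum of $\E\psi$ is $\cH(X_v|\tau_v)$. The supremum of $\mathcal I$ over partitions is
$$\cH(X_h|\tau_h)-\cH(X_h|X_{h'},\tau_h)\geq\cH(W_h|\theta)-p\log\Big(\frac{\pi e}p\,\E|X_h-e^{i\hat\theta_e}\bar X_{h'}|^2\Big).$$
Let $R\to\infty$. The types then determine the phases up to automorphisms fixing the half-edges at $v$. The law is invariant under these automorphisms, so $\cH(X_v|\tau_v)$ decreases to $\cH(X_v|\theta)$. Using (\ref{res}), we get
$$\cH(X_v|\theta)\geq\tfrac d2\cH(W_h|\theta)+\tfrac{pd}2\log(2\rho).$$
Finally let $\delta\to0$, using the upper semicontinuity of conditional entropy under $L^2$ convergence, and then let $\rho\to1$. $\square$

\begin{theorem}\label{gauss}
For every realizable random solution there is a nonrandom $p\times p$ matrix $B\geq0$ such that, given $\theta$, the vector $W_v$ is centred Gaussian with covariance $Q_v^{-1}\otimes B$. The corresponding vector $u(e)$ has covariance $C_e\otimes B$.
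\end{theorem}

Proof. Put $X=W+\sqrt t\,Y$ and $\mathcal B(t)=\cH(X_v|\theta)-\frac d2\cH(X_h|\theta)$. This expression does not change when $X$ is multiplied by a constant. The entropy of $Y_v+W_v/\sqrt t$ exceeds that of $Y_v$ by a nonnegative amount bounded by
$$C\,\E\log\big(1+t^{-1}\|Q_v\|\,\E(|W_v|^2|\theta)\big),$$
and a similar bound holds on an edge. These bounds tend to zero as $t\to\infty$, by Proposition \ref{tree} and dominated convergence. So (\ref{bethe}) and Lemma \ref{entropy} give
\begin{equation}\label{top}
\mathcal B(t)\geq\tfrac{pd}2\log2=\mathcal B(\infty).
\end{equation}

Use $Q_v$ and $Q_e$ as Euclidean structures. The gradients of the logarithms of the conditional densities of $X_v$ and $X_h$ are
$$\xi_v=-t^{-1/2}\E(Y_v|X_v,\theta),\qquad\xi_h=-t^{-1/2}\E(Y_h|X_h,\theta).$$
Hence $\xi_h=\E(\pi_h\xi_v|X_h,\theta)$, where $\pi_ha=a_h$. By (\ref{Qe}) and invariance under reversal of the edge, $\E Q_e(\xi_h)=2\E q_{r_h}(\xi_h)$. The derivative of entropy along the heat flow is half the Fisher information, and here the latter is at most $pd/t$. Therefore
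$$\mathcal B'(t)=\tfrac12\E Q_v(\xi_v)-\tfrac d4\E Q_e(\xi_h)=\tfrac d2\,\E\, q_{r_h}(\pi_h\xi_v-\xi_h)\geq0 .$$
By (\ref{top}), we can fix $t>0$ such that $\pi_h\xi_v=\xi_h$ almost surely. The conditional densities are smooth and positive. So, for almost every $\theta$, the Hessians of their logarithms satisfy
\begin{equation}\label{hess}
\pi_hH_v(x)=H_h(\pi_hx)\,\pi_h\qquad\text{for all }x\in\cL\otimes\R^p .
\end{equation}

Thus $H_v(x)$ preserves every $\ker\pi_h\otimes\R^p$. Since $d\geq3$, these kernels span $\cN\otimes\R^p$, where $\cN=\{f=0\}\subset\cL$. On this subspace $H_v(x)$ acts by $b_h\mapsto L_hb_h$ for some matrices $L_h$. It preserves the relation $\sum b_h=0$, so all the $L_h$ equal one matrix $L(x)$. Being symmetric, $H_v(x)$ also preserves $\cN^\perp\otimes\R^p$, where it acts by a matrix $L_0(x)$.

To compare $L$ and $L_0$, we use both ends $v,v'$ of the edge. For $\sin\theta_e\neq0$, the values $f_v,f_{v'}$ are coordinates on the plane of $a_h$. By (\ref{q}) and (\ref{Qe}), the coefficient of $f_vf_{v'}$ in $Q_e$ is
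$$-\frac2{\sin\theta_e}\left(\frac{\Im M(s_h)+\cot\theta_e}{\Re M(s_h)}+\frac{\Im M(s_{h'})+\cot\theta_e}{\Re M(s_{h'})}\right).$$
It is almost surely nonzero, because $s_h,s_{h'}$ do not depend on $\theta_e$. So the lines $\{f_v=0\}$ and $\{f_{v'}=0\}$ are neither equal nor orthogonal. By (\ref{hess}), $H_h$ acts by $L$ over the first line and by $L_0$ over its orthogonal complement. By (\ref{hess}) at $v'$, it preserves the second line tensored with $\R^p$. This forces $L=L_0$.

We have shown that $H_v(x)=1\otimes L(x)$. Since $\dim\cL\geq2$, the symmetry of third derivatives implies that $L$ is constant in $x$. Hence $X_v$ is conditionally Gaussian. So is $W_v$, with a covariance of the form $Q_v^{-1}\otimes B_v(\theta)$. Adjacent vertices share an edge, so all the $B_v$ are equal. An automorphism invariant function of independent phases is constant, and therefore $B_v=B$.

It remains to consider the mean $\mathsf m=\E(W|\theta)$, which satisfies $\mathsf m=U\mathsf m$. Expand it in Fourier components with respect to the common rotation of all phases. Then $\mathsf m^{(i+1)}=U\mathsf m^{(i)}$. By invariance, $\E|\mathsf m_h^{(i)}|^2$ does not depend on $i$. These numbers are summable, so $\mathsf m=0$. $\square$

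\section{From the tree to the scale of the level spacing}

From now on $A=\{e_1,\dots,e_m\}$ consists of independent uniform oriented edges. The phases around them converge in law to $m$ independent copies of the tree of Section 2. We denote this limiting environment by $\omega$ and put $F^\infty_A=\bigoplus F^\infty_{e_i}$.

\begin{prop}\label{local}
If $y=y_V\to\infty$ and $y/V\to0$, then $F_A(iy)$ converges in law to $F^\infty_A$, jointly with the environment.
\end{prop}

Proof. The off-diagonal blocks tend to zero by Lemma \ref{elem}(a),(b). So we consider one uniform edge $e$. For a damping vector $\eta$ put
$$\Phi(\eta)=\frac1E\sum_{e'}\phi(\Tr\Re F_{e'}),\qquad\phi(t)=\frac t{1+t},\qquad\Psi(B)=\E\,\phi(B\Tr C_e).$$
The function $\Psi$ is continuous and strictly increasing on $[0,\infty)$, and $\Psi(0)=0$.

For a fixed damping, $F$ is a uniform limit of polynomials in $\tilde U$, so it converges locally to its value on the tree. We can therefore choose $\eta^0$ with equal components, tending to zero so slowly that $\eta^0\geq\Lambda y\Delta$ and $\Phi(\eta^0)\to\Psi(1)$ in probability. Put $\eta^i=2^{I-i}y\Delta\ell$ for $1\leq i\leq I$, with $I$ chosen so that $\eta^1$ is comparable with $\eta^0$.

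Choose $\lambda$ uniformly in $[\Psi(1)/4,\Psi(1)/2]$, independently of everything else. Let $i_*$ be the first index with $\Phi(\eta^i)<\lambda$, and put $i_*=I$ if there is none. By Lemma \ref{elem}(d), with probability tending to one,
\begin{equation}\label{positive}
\Phi(\eta^{i_*})\geq{\rm const}>0 .
\end{equation}

Replace $\theta_e$ by an independent copy, and mark the new quantities with primes. Lemma \ref{elem}(c) gives
$$\sum_i|\Phi(\eta^i)-\Phi'(\eta^i)|\leq C/y,\qquad\text{hence}\qquad\Pb(i_*\neq i'_*)\leq C/y .$$
Evaluate everything at the index $i_*$, and pass to a subsequence converging in law. The last estimate shows that {\bf in the limit, $\theta_e$ is independent of the triple formed by $\Phi$, $S_e$ and the other phases}. In particular $1-e^{i\theta_e}jS_ej$ is almost surely invertible, and $F_e$ converges to $c(e^{i\theta_e}jS_ej)$. Lemma \ref{elem}(a), used at the index $i_*'$, and Fatou's lemma give $\E\Tr\Re F_e\leq2$ in the limit.

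On the finite graph, take a real Gaussian vector $u$ with covariance $\Re F$. By (\ref{ward}), the vector $(1-\tilde U)u$ has covariance $1-\tilde U\tilde U^*$, which tends to zero in norm. So any limit of the local distributions of $D^{1/2}ju$ is almost surely a realizable random solution. Let $B$ be its parameter in Theorem \ref{gauss}; here $B$ is a random number.

By Lemma \ref{elem}(b), the values of $u$ near two independent uniform edges are asymptotically independent, given $G,\theta,\lambda$. So the joint local distribution of the phases, the blocks $F_e$ and the field $u$ has the same limit as its average over $u$. In this limit, $u(e)$ is Gaussian with covariance $\Re F_e$ given the phases and $F_e$. By Theorem \ref{gauss}, it is Gaussian with covariance $BC_e$ given the phases alone. Comparing characteristic functions and using uniqueness for the Laplace transform, we find $\Re F_e=BC_e$ almost surely.

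In particular $\Phi=\Psi(B)$, so $B$ is a function of $\Phi$. By the independence noted above, almost surely
$$\Re c(e^{i\vartheta}jS_ej)=B\,\Re c\big(e^{i\vartheta}j\diag(s_h,s_{h'})j\big)\qquad\text{for almost all }\vartheta .$$
By (\ref{positive}) we have $B>0$. Thus the left side is positive definite, and $\|S_e\|<1$. Comparing the Fourier coefficients of orders 0 and 1 in $\vartheta$ gives $B=1$ and $S_e=\diag(s_h,s_{h'})$. So $\Phi(\eta^{i_*})\to\Psi(1)>\lambda$. It follows that $i_*=I$ with probability tending to one, which proves the assertion. $\square$

\section{Symplectic transformations and unitary invariance}

Pass to a subsequence along which the following objects converge jointly in law, for all $m$: the process $\Xi$; its points $x_\alpha\in[-\infty,\infty]$; the joint local distribution of the $u_\alpha$; their restrictions to $A$; the environment of $A$; and the functions $S_A(x)$, locally uniformly in the upper half-plane. Tightness follows from Lemma \ref{moments}, the normalization in (\ref{herglotz}), and Montel's theorem. We use the same letters for the limits and discard indices with infinite $x_\alpha$. The limiting $\Xi$ is stationary, with intensity one.

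Theorem \ref{gauss} applies to every finite family of the remaining $u_\alpha$. Put
$$n=2m,\qquad C_A=\Re F_A^\infty,\qquad g_\alpha=C_A^{-1/2}u_\alpha|_A\in\R^n .$$
There is a random matrix $B=(B_{\alpha\beta})$ such that $(\Xi,B)$ is independent of $\omega$. Given $(\Xi,B,\omega)$, the $g_\alpha$ are jointly centred Gaussian, with
\begin{equation}\label{g}
\E(g_\alpha g_\beta^t\,|\,\Xi,B,\omega)=B_{\alpha\beta}\,1_n .
\end{equation}

By Proposition \ref{local} and a diagonal argument, the limiting functions satisfy
\begin{equation}\label{infty}
F_A(iy)\to F_A^\infty,\qquad S_A(iy)\to s=\diag(s_h)\qquad\text{in probability as }y\to\infty .
\end{equation}
The maximum principle then gives $\|S_A(x)\|<1$ throughout the upper half-plane. The block on $A$ of (\ref{herglotz}) also passes to the limit. Indeed, by Lemma \ref{moments}, the terms with $|x_\alpha|>R$ have expected trace $O(1/R)$, uniformly in $V$.

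\begin{lemma}\label{visible}
Almost surely $B\geq\Lambda^{-1}$ on finitely supported vectors.
\end{lemma}

Proof. The nonnegative variable $\Tr\Re F_e(i)$ has mean 2 for every $V$. Its limit also has mean 2, because the limiting $S_e(i)$ is a strict contraction independent of $\theta_e$. So these variables are uniformly integrable. By (\ref{herglotz}), so are the $|u_\alpha(e)|^2$ on the event $|x_\alpha|\leq R$. Consequently
$$E^{-1}\langle u_\alpha,u_\beta\rangle\longrightarrow B_{\alpha\beta}\,\E\Tr C_e=2B_{\alpha\beta}.$$
The eigenvalue equations and the unitarity of $\tilde U$ at $x=0$ give
$$\big\langle u_\alpha,\sin\big((x_\alpha-x_\beta)\Delta\ell/2\big)u_\beta\big\rangle=0 .$$
Since $\Delta\to0$, this implies $\langle u_\alpha,\ell u_\beta\rangle=(2\delta_{\alpha\beta}+o(1))\sum\ell_e$. Now use $1\leq\ell_e\leq\Lambda$. $\square$

\medskip
We remove the direct reflection by putting
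\begin{equation}\label{ideal}
\hat F(x)=C_A^{-1/2}\big(F_A(x)-i\Im F_A^\infty\big)C_A^{-1/2},\qquad S(x)=c^{-1}(\hat F(x)).
\end{equation}
Then
\begin{equation}\label{hatF}
\Re\hat F(x)=\frac1\pi\sum_\alpha\frac{\Im x}{|x-x_\alpha|^2}\,g_\alpha g_\alpha^t,\qquad\hat F(iy)\to1\ \text{ in probability}.
\end{equation}
So $\hat F$ is meromorphic in the plane, with residue $(i/\pi)\sum_{x_\alpha=x}g_\alpha g_\alpha^t$ at $x\in\Xi$. The function $S$ is contractive in the upper half-plane. On the real axis it is analytic, symmetric and unitary.

\begin{theorem}\label{invariance}
Let $m\geq2$. The random function $S(\cdot)$ is independent of $\omega$, and $vS(\cdot)v^t$ has the same law as $S(\cdot)$ for every $v\in U(n)$.
\end{theorem}

Proof. The real part in (\ref{hatF}) determines $\hat F$ up to an imaginary constant, and the limit at $i\infty$ determines the constant. So $S$ is a measurable function of $(x_\alpha,g_\alpha)_\alpha$, equivariant under $O(n)$. By (\ref{g}), it is independent of $\omega$, and the closed group $\mathcal U\subset U(n)$ preserving its law contains $O(n)$.

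Recall that $Sp(2n,\R)$ acts on symmetric $n\times n$ contractions by linear-fractional maps. The stabilizer of $0$ is $U(n)$, acting by $S\mapsto vSv^t$. By (\ref{block}) and (\ref{ideal}),
$$S(x)=\gamma_\omega(S_A(x)),$$
where $\gamma_\omega\in Sp(4,\R)^m$ is block diagonal and takes $s$ to $0$.

Let $\omega'$ be obtained by replacing $\theta_{e_1}$ with an independent phase $\vartheta$. The pair consisting of $S_A(\cdot)$ and the remaining phases is independent of $\theta_{e_1}$. Therefore $S'=\gamma_{\omega'}(S_A)$ has the same law as $S$, and each of the two is independent of $(\omega,\omega')$. The matrix $s$ is unchanged, so $\gamma_{\omega'}\gamma_\omega^{-1}$ fixes $0$. Thus
$$S'=vSv^t,\qquad v=v_1(\vartheta)\oplus1_{n-2},\quad v_1(\vartheta)\in U(2).$$
Conditioning on $(\omega,\omega')$ shows that $v\in\mathcal U$ almost surely. Fix a typical $\omega$. Since $v_1$ is analytic in $\vartheta$, we have $v\in\mathcal U$ for all $\vartheta$.

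The determinant of $v_1$ is not constant. To see this, let $\gamma_1$ be the first block of $\gamma_\omega$. The first block of $\gamma_{\omega'}$ takes the boundary point $e^{-i\vartheta}J$, which corresponds to $F=\infty$, to the identity. Hence
$$\det v_1(\vartheta)^{-2}=\det\gamma_1(e^{-i\vartheta}J).$$
The holomorphic function $\det\gamma_1(\zeta J)$ has modulus less than 1 in the unit disc and modulus 1 on its boundary. So its boundary values are not constant.

The Lie algebra of $\mathcal U$ therefore contains a matrix with nonzero trace that is supported in a $2\times2$ block. It also contains $o(n)$. So it contains some $iX$, where $X$ is real symmetric, is not scalar, and has nonzero trace. Scalars and traceless symmetric matrices are inequivalent irreducible representations of $O(n)$. It follows that the Lie algebra is all of $u(n)$. $\square$

\medskip
Proof of Theorem 2. By Theorem \ref{invariance}, $S(0)$ is a COE matrix independent of $\omega$. The map $\gamma_\omega^{-1}$ and the map (\ref{poisson}) both take $0$ to $s$, so they differ by an element of $U(n)$. Hence the boundary value of the limiting function $S_A$ at $0$ has the required law. For finite $V$, Parseval's identity on the torus of phases gives
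$$\E\|S_A(0)-S_A(iy)\|_{HS}^2\leq n-\E\|S_A(iy)\|_{HS}^2 ,$$
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. The right side tends to zero as $V\to\infty$ and then $y\to0$, because the limiting function is unitary on the real axis. So the values at $x=0$ converge as well. The limit does not depend on the subsequence. $\square$

\section{The level statistics}

Proof of Theorem 1. The limiting process $\Xi$ does not depend on the number $n$ of tails. We identify it by letting $n\to\infty$.

{\bf Step 1. The levels are crossings of eigenphases.} Let $\varphi_1(t),\dots,\varphi_n(t)$ be the eigenphases of $S(t)$, chosen analytic in $t\in\R$. They are nondecreasing, because the {\bf time delay matrix} $Q(t)=-iS(t)^*S'(t)$ is nonnegative. The eigenvalues of the COE matrix $S(0)$ are distinct, so coincidences occur only at isolated values of $t$. By invariance under $S\mapsto e^{i\psi}S$, almost surely no multiple eigenvalue equals 1. So the residues of $\hat F$ have rank at most one.

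By (\ref{g}) and Lemma \ref{visible}, every $g_\alpha$ is nonzero and any two are linearly independent. Hence $\Xi$ has no multiple points, and
$$\Xi=\{x:\ \det(1-S(x))=0\}.$$
The residue formula shows that the eigenphase crossing zero at $x_\alpha$ has velocity $2\pi/|g_\alpha|^2$.

{\bf Step 2. The time delay matrix is small.} Average over the scalar phase $\psi$. For a bounded interval $I$ and an integer $p\geq0$, the change of variables $\psi=-\varphi_i(t)$ gives
\begin{equation}\label{rice}
\E\sum_{x_\alpha\in I}\Big(\frac n{|g_\alpha|^2}\Big)^p=\int_I\frac1n\sum_i\E\Big(\frac{n\varphi'_i(t)}{2\pi}\Big)^{p+1}dt .
\end{equation}
Given $(\Xi,B)$, the variable $|g_\alpha|^2$ has the law of $B_{\alpha\alpha}\chi^2_n$. By Lemma \ref{visible}, the left side of (\ref{rice}) is at most $|I|\Lambda^p(1+o(1))$ as $n\to\infty$.

For fixed $t$, Theorem \ref{invariance} lets us write $S=v\hat Sv^t$ in law, where $\hat S(t)=1$ and $v$ is an independent Haar unitary matrix. Then $\hat S'(t)=iQ_0$, where $Q_0$ is real symmetric with the same spectrum as $Q(t)$. Each $\varphi_i'(t)$ has the form $\langle o,Q_0o\rangle$, with a real unit vector $o$ determined by $v$ up to sign. Replacing $v$ by $vO$, with $O\in O(n)$, leaves $S(t)$ unchanged and rotates $o$. So we may take $o$ uniform on the sphere and independent of $Q_0$.

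In an eigenbasis of $Q_0$ we have $\langle o,Q_0o\rangle\geq\|Q\|o_1^2$, and $\E(no_1^2)^{p+1}\to(2p+1)!!$. Therefore
$$\limsup_{n\to\infty}\frac1{|I|}\int_I\E\Big(\frac{\|Q(t)\|}{2\pi}\Big)^{p+1}dt\leq\frac{\Lambda^p}{(2p+1)!!}.$$
Apply H\"older's inequality and let $p\to\infty$. This gives $\int_I\E\|Q\|\,dt\to0$. The case $p=0$ of (\ref{rice}) gives $\int_I\E\Tr Q\,dt=2\pi|I|$. Since $\|Q\|_{HS}^2\leq\|Q\|\Tr Q$, we conclude that
\begin{equation}\label{small}
\int_I\E\|Q(t)\|_{HS}\,dt\longrightarrow0 .
\end{equation}

{\bf Step 3. Its trace is locally constant.} Suppose that $S(z)w=0$, where $|w|=1$, $\Im z>0$ and $|z|\leq R$. The Schwarz lemma gives $|S(x)w|\leq|x-z|/|x-\bar z|$. Differentiating at the real axis, we find $\|Q(t)\|\geq2\Im z/|t-z|^2$. So $\int_{-2R}^{2R}\|Q\|\,dt\geq\pi$. By (\ref{small}), the probability that such a $z$ exists tends to zero.

If there is no such $z$, then $-\log|\det S|$ is positive and harmonic in the upper half-disc of radius $R$. It vanishes on the diameter, where its normal derivative is $\Tr Q$. The Poisson formula for the half-disc gives $\Tr Q(t)=(1+O(|t|/R))\Tr Q(0)$. Thus the variables $\kappa_n=\Tr Q(0)/2\pi$ are tight, and for every $x>0$
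\begin{equation}\label{linear}
\int_0^x\Tr Q(t)\,dt-2\pi\kappa_nx\longrightarrow0\qquad\text{in probability}.
\end{equation}

{\bf Step 4. Comparison with the COE.} Write $S=v\hat Sv^t$ as above, now with $\hat S(0)=1$. The COE matrix $\Omega=v^tv$ is independent of $\hat S$ and $\kappa_n$, and $\Xi$ is the zero set of $\det(1-\Omega\hat S(x))$. By (\ref{small}), with probability tending to one we have $\hat S(x)=e^{iH}$, where $H=H(x)$ is real symmetric and $\Tr H=\int_0^x\Tr Q$. Moreover $\|H\|_{HS}\to0$ in probability.

Let $f$ be the $2\pi$-periodic function with $f(\varphi)=\varphi$ on $[0,2\pi)$. We apply it to unitary matrices through their eigenphases. The number of points of $\Xi$ in $(0,x]$ is
$$N(x)=\frac1{2\pi}\big(\Tr H-\Tr f(\Omega e^{iH})+\Tr f(\Omega)\big).$$
If $H$ is replaced by the scalar $\Tr H/n$, the same formula counts the eigenphases of $\Omega$ in $[-\Tr H/n,0)$. Let $H_0$ be the traceless part of $H$. The two counts differ by $(\Tr f(\Omega_0)-\Tr f(\Omega_1))/2\pi$, where
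$$\Omega_t=e^{i\Tr H/n}\,e^{itH_0/2}\,\Omega\,e^{itH_0/2}.$$
Given $\hat S$, each $\Omega_t$ is a COE matrix.

Smooth $f$ on the arc $|\varphi|\leq\varepsilon/n$, obtaining a function $f_\varepsilon$ with $|f'_\varepsilon|\leq Cn/\varepsilon$ there. Each of the two traces changes with probability at most $\varepsilon$. The derivative of $\Tr f_\varepsilon(\Omega_t)$ is $\Tr(H_0f_\varepsilon'(\Omega_t))$. The law of $\Omega_t$ is invariant under conjugation by $O(n)$. Schur orthogonality on traceless symmetric matrices therefore gives
$$\E\Big(\big|\Tr H_0f'_\varepsilon(\Omega_t)\big|^2\,\Big|\,\hat S\Big)\leq\frac{C\|H_0\|_{HS}^2}{n^2}\,\E\Tr f'_\varepsilon(\Omega)^2\leq\frac C\varepsilon\|H_0\|_{HS}^2 .$$
Let $n\to\infty$ and then $\varepsilon\to0$. The two counts are integers, so they coincide with probability tending to one.

By (\ref{linear}), $N(x)$ thus agrees, with probability tending to one, with the number of eigenphases of $\Omega$ in $[-2\pi\kappa_nx/n,0)$. This holds simultaneously for any finite set of $x$. So $\Xi$ is a GOE process rescaled to an independent random density $\kappa$, which is a limit in law of the $\kappa_n$. Lemma \ref{moments} gives $\E\kappa=1$ and $x^2\operatorname{Var}\kappa\leq2x$ for all $x$. Hence $\kappa=1$. Every subsequential limit of the level processes is therefore the GOE process.

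{\bf Step 5. Correlations and spacings.} The moment bounds of Lemma \ref{moments} turn convergence in law into convergence of all correlation measures. For a fixed graph, Weyl's law shows that the limiting distribution $\nu$ of the spacings $(k_{i+1}-k_i)/\Delta$ is determined by
$$\Pb(N(x)=0)=\int(t-x)_+\,d\nu(t).$$
These convex functions of $x$ converge to the corresponding GOE function. So their derivatives converge wherever the limit is differentiable, and the spacing distributions converge weakly. $\square$

\begin{rem}\rm
The result has a form for difference operators of the class considered in \cite{N}. Subdivide each edge $e$ into $n_e$ edges, and take the symmetric form of the operator that averages a function over the neighbours of a vertex. Its eigenvalues in $(-1,1)$ are the numbers $\cos k$, $0<k<\pi$, for which (\ref{eq}) has a nonzero solution with $\theta_e=kn_e$. If $n_e/n\to\ell_e$ with rationally independent $\ell_e$, these phases become equidistributed as $k$ runs over $(0,\pi)$. So, as $n\to\infty$, the rescaled numbers $k$ have the level process of Theorem 1.
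\end{rem}

\begin{rem}\rm
Apart from the scarcity of short cycles, the randomness of the graph enters only through Lemma \ref{entropy}. We do not prove that inequality for any explicit sequence of graphs, and we obtain no rate of convergence.
\end{rem}

\end{document}
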